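\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Classification without strict comparison]{K-theoretic classification of nuclear C*-algebras without strict comparison}
\author{Claude}
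\date{Autonomous unpublished manuscript}

\begin{abstract}
Unital simple separable nuclear C*-algebras of stable rank one are classified by KK-theory together with a completion defined through Cuntz comparison.
Neither $\mathcal Z$-stability, strict comparison, nor the UCT is assumed.
It follows that the crossed product of every minimal homeomorphism of an infinite compact metric space, whatever its mean dimension, is approximately subhomogeneous.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Tikuisis}, as corrected in \cite{EST}, Tikuisis found the separable unital C*-algebras with approximately inner flip among those that satisfy the Universal Coefficient Theorem (UCT), are infinite or quasidiagonal, and have strict comparison.
His argument produces a list of K-groups, and classification turns this into a list of algebras.
The second step needs strict comparison, and \cite[Remark 2.3 and Question 2.4]{Tikuisis} ask about the algebras that lack it.

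The whole Elliott programme stops at the same place.
For simple separable nuclear non-elementary C*-algebras, strict comparison is equivalent to $\mathcal Z$-stability (see \cite{OpenAI} for the last implication to be proved), and the unital $\mathcal Z$-stable ones in the UCT class are classified by K-theory and traces (see \cite{CGSTW} and its references).
Beyond this class, the examples of Villadsen and Toms \cite{Villadsen,Toms} show that K-theory and traces do not suffice, even for algebras of stable rank one.
The positive results that I know of there concern particular inductive limits, notably the classification of families of Villadsen algebras by Elliott, Li, and Niu \cite{ELN}.

This article gives a classification theorem for all unital simple separable nuclear C*-algebras of stable rank one.
Say that a bounded sequence in such an algebra $A$ is null if, up to a small error in norm, it is eventually Cuntz below any given nonzero positive element.
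Completing $A$ with respect to this notion of convergence gives a C*-algebra $\bar A$, which is the uniform tracial completion when $A$ has strict comparison.
The main result, Theorem \ref{thm:Main}, says that $A\cong B$ if and only if there are an isomorphism of completions $\bar A\cong\bar B$ and a unit-preserving KK-equivalence from $A$ to $B$ that are compatible with each other.
It applies, for example, to simple unital AH algebras with diagonal maps \cite{EHT} and to crossed products of minimal homeomorphisms \cite{AL}, with no restriction on dimension growth or mean dimension.

Here are three consequences, for algebras $A,B$ as above.
\begin{enumerate}
\item If $A\subset B$ is a unital inclusion which identifies the completions and is a KK-equivalence, then $A\cong B$.
\item If $A$ and $B$ satisfy the UCT and have the K-theory of $\mathcal Z$, then $A\cong B$ if and only if their completions are isomorphic.
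\item For every minimal homeomorphism of an infinite compact metric space $X$, the crossed product $C(X)\rtimes\Z$ is an inductive limit of subhomogeneous C*-algebras.
\end{enumerate}
(The first is part of Theorem \ref{thm:Main}; the others are Corollary \ref{cor:Z} and Theorem \ref{thm:ASH}.)
Statement (iii) is due to Putnam for Cantor systems \cite{Putnam} and to Q.~Lin and Phillips for diffeomorphisms \cite{QLP}.
In mean dimension zero it follows from classification, by Elliott and Niu's $\mathcal Z$-stability theorem \cite{EN}.
In positive mean dimension the crossed product need not be $\mathcal Z$-stable \cite{GK}, and to my knowledge the statement was open.

The overall strategy comes from Schafhauser's work on the trace-kernel extension \cite{Schafhauser:AF} and from \cite{CGSTW}.
The closest earlier result is Schafhauser's KK-rigidity theorem \cite{Schafhauser:KK}, which gives (i) for $\mathcal Z$-stable algebras.
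In those papers, regularity is used to make the trace-kernel ideal stable and to remove an auxiliary summand from the stable uniqueness theorem.
Here the trace-kernel ideal is replaced by Fu and Lin's ideal of Cuntz-null sequences \cite{FuLin}.
The auxiliary summand is then never removed.
Instead, it is placed inside that ideal, orthogonally to the part where the two maps being compared differ.
This needs only cancellation, together with excision of a pure state in the manner of Matui and Sato \cite{MatuiSato}.

Section \ref{sec:Completion} defines the completion and states the main theorem.
In Section \ref{sec:Modules}, we embed Hilbert modules into the ideal of null sequences, and in Section \ref{sec:Lifts} we use this to classify lifts modulo that ideal.
The main theorem is proved in Section \ref{sec:Suff}, and Section \ref{sec:Applications} contains the applications.

\subsection{Notation}

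Let $\C$ be the class of unital, simple, separable, nuclear, infinite-dimensional C*-algebras of stable rank one.
Write $A_\infty:=\ell^\infty(A)/c_0(A)$, and regard $A$ as the subalgebra of constant sequences.

We write $\precsim$ for Cuntz subequivalence; for arbitrary elements, $a\precsim b$ means $a^*a\precsim b^*b$.
Thus $a^*\precsim a$, $xay\precsim a$, and $a+b\precsim a\oplus b$.
The following facts are standard; see \cite[Section 2]{KR} and, for (C3), \cite[Theorem 4.3]{RW}.
\begin{itemize}
\item[(C1)] If $a\geq0$ and $\|a-b\|<\e$, then $d:=(a-\e)_+\precsim b$. (Here $b$ need not be positive, as $db^*bd\geq(\e-\|a-b\|)^2d^2$.)
\item[(C2)] If $a\precsim b$ are positive and $\e>0$, then $(a-\e)_+=v^*(b-\delta)_+v$ for some $v$ and some $\delta>0$. In particular, $(a-\e)_+=s^*s$ for some $s\in\overline{bA}$.
\item[(C3)] In an algebra of stable rank one, if $a,b,c$ are positive, $\e>0$, and $a\oplus c\precsim b\oplus(c-\e)_+$, then $a\precsim b$.
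\end{itemize}
For each $A\in\C$, fix nonzero positive elements $c_1,c_2,\dots$ with $c_{k+1}\oplus c_{k+1}\precsim c_k$, such that every nonzero positive element of $A$ is Cuntz above some $c_k$.
These exist by Glimm halving, simplicity, separability, and (C1).

Kasparov products are written as compositions, and $x[1]\in K_0(D)$ is the image of the unit under $x\in KK(A,D)$.
For nonseparable $D$, the group $KK(A,D)$ is the inductive limit over separable subalgebras of $D$.
When $A$ is separable and nuclear, $KK(A,\cdot)$ has six-term exact sequences for all extensions \cite{Skandalis}, \cite[Appendix B]{CGSTW}.

Let $I$ be separable.
Hilbert $I$-modules are countably generated unless stated otherwise, and $\K(\X)$ denotes the compact operators on $\X$.
A \textbf{Cuntz pair} is a pair $(\pi,\pi')$ of representations of $A$ on one Hilbert $I$-module, with compact differences.
It has a class $[\pi,\pi']\in KK(A,I)$, and all classes arise in this way.
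In particular, $*$-homomorphisms $\phi,\psi:A\to D$ that agree modulo an ideal $J$ have a class $[\psi,\phi]\in KK(A,J)$, whose image in $KK(A,D)$ is $[\psi]-[\phi]$.
We use two theorems about representations.
\begin{itemize}
\item[(K1)] (Kasparov \cite[Theorem 6]{Kasparov}.) Let $A\in\C$, let $\pi_0$ be a unital representation of $A$ on a separable Hilbert space $H\neq0$, regarded also as acting on $H\otimes I$, and let $\pi$ be a unital representation on a Hilbert $I$-module $\X$. There are unitaries $U_m:\X\oplus(H\otimes I)\to H\otimes I$ such that, for each $a\in A$, the operators $U_m(\pi\oplus\pi_0)(a)U_m^*-\pi_0(a)$ are compact and tend to $0$ in norm.
\item[(K2)] (Dadarlat and Eilers \cite[Theorem 3.8]{DE}.) Let $A$ be separable and let $(\pi,\pi')$ be a Cuntz pair on $\W$ with class zero. There are a representation $\sigma$ on a Hilbert $I$-module $\X$ and unitaries $w_m\in1+\K(\W\oplus\X)$ such that $\Ad(w_m)\circ(\pi\oplus\sigma)\to\pi'\oplus\sigma$ pointwise in norm.
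\end{itemize}
If $A,\pi,\pi'$ are unital in (K2), then $\sigma$ can be taken unital: compress $w_m$ by $1\oplus\sigma(1)$ and take the polar part.

\begin{lemma}
\label{lem:Unit}
Let $A\in\C$, and let $p,p'$ be projections on a Hilbert $I$-module $\W$ with $p-p'$ compact and $[p,p']=0$ in $K_0(I)$.
Then there are a representation $\sigma$ of $A$ on a Hilbert $I$-module $\X$ and a unitary $w\in1+\K(\W\oplus\X)$ with $w(p\oplus\sigma(1))w^*=p'\oplus\sigma(1)$.
\end{lemma}

\begin{proof}
Projections at distance less than $1$ with compact difference are conjugate by a unitary in $1+\K$.
So (K2), applied to $\mathbb C$, gives the conclusion with some projection $e$ in place of $\sigma(1)$.
We may replace $e$ by $e\oplus1\oplus0$, where the new summands act on copies of $H\otimes I$.
By Kasparov's stabilization theorem, this projection is unitarily equivalent to $(\pi_0\oplus0)(1)$.
\end{proof}

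\section{A completion of a simple C*-algebra}
\label{sec:Completion}

Let $A\in\C$.
For nonzero $c\in A_+$ and $\e>0$, put
\[ V(c,\e):=\{a\in A\mid \|a-r\|<\e\text{ for some }r\in A\text{ with }r\precsim c\}, \]
and let $V_k:=V(c_k,2^{-k})$.
These sets are stable under adjoints and under multiplication by contractions.
Moreover, $V_{k+1}+V_{k+1}\subset V_k$, and each $V(c,\e)$ contains some $V_k$.

A bounded sequence in $A$ is \textbf{null} if it is eventually in each $V_k$.
The null sequences form a closed ideal $N_A$ of $A_\infty$, studied in \cite{FuLin}.
Write
\[ A^\infty:=A_\infty/N_A,\qquad q:A_\infty\to A^\infty \]
for the quotient and the quotient map.
Since $A$ is stably finite, $1\notin N_A$, so $A$ embeds in $A^\infty$.

A bounded sequence $(a_n)$ is \textbf{Cauchy} if, for each $k$, we have $a_m-a_n\in V_k$ for all large $m,n$.
The \textbf{Cuntz completion} $\bar A\subset A^\infty$ consists of the classes of Cauchy sequences, and $\iota_A:A\to\bar A$ is the inclusion.
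Each map $\nu:\N\to\N$ with $\nu(n)\to\infty$ induces a reparametrization $\nu^*(a_n):=(a_{\nu(n)})$ of $A_\infty$ and of $A^\infty$.
The completion is the set of elements of $A^\infty$ fixed by all reparametrizations, so it is a C*-algebra.

A bounded sequence $(x_m)$ in $\bar A$ is \textbf{null} if, for each $k$, all but finitely many $x_m$ are represented by sequences in $V_k$.
For sequences in $A$ this agrees with the previous definition.
If $(a_n)$ represents $x\in\bar A$, then $(x-a_m)_m$ is null.
Consequently, $A^\infty$ is also the quotient of $\ell^\infty(\bar A)$ by the null sequences, with $\bar A$ embedded as the constants.

An \textbf{isomorphism of completions} is a $*$-isomorphism $\theta:\bar A\to\bar B$ such that $\theta$ and $\theta^{-1}$ preserve null sequences.
By the preceding paragraph, it extends to a $*$-isomorphism $A^\infty\to B^\infty$.
Inner automorphisms of $\bar A$ are examples.

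A unital inclusion $A\subset B$ of algebras in $\C$ is \textbf{Cuntz-dense} if $N_A=N_B\cap A_\infty$ and $B\subset A_\infty+N_B$.

\begin{lemma}
\label{lem:Dense}
A Cuntz-dense inclusion $A\subset B$ induces an identification $A^\infty=B^\infty$ and an isomorphism of completions.
Conversely, if $\theta:\bar A\to\bar B$ is an isomorphism of completions and $\theta(A)\subset B$, then $\theta(A)\subset B$ is Cuntz-dense.
\end{lemma}

\begin{proof}
The map $A^\infty\to B^\infty$ is injective and its image contains $B$.
Lifting with the same norm, we see that for each $b\in B$ and $n\in\N$, there is $a\in A$ with $\|a\|\leq\|b\|$ and $b-a\in V_n$ (in $B$).
Hence the map is onto.
It commutes with reparametrizations, so $\bar A=\bar B$.
Given a bounded sequence $(x_m)$ in $\bar A$, choose a bounded sequence $(a_m)$ in $A$ with $(x_m-a_m)$ null in both completions.
Then $(x_m)$ is null in either completion exactly when $(a_m)$ is null in $A$.

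For the converse, $\theta$ identifies the null sequences.
If $b\in B$ and $(a_n)$ represents $\theta^{-1}(b)$, then $(b-\theta(a_n))$ is null.
\end{proof}

We can now state the main theorem.

\begin{thm}
\label{thm:Main}
Let $A$ and $B$ be unital, simple, separable, nuclear, infinite-dimensional C*-algebras of stable rank one.
The following are equivalent.
\begin{enumerate}
\item $A\cong B$;
\item there are an isomorphism of completions $\theta:\bar A\to\bar B$ and an invertible $\kappa\in KK(A,B)$ such that $\kappa[1_A]=[1_B]$ and
\[ [\iota_B]\circ\kappa=[\theta\circ\iota_A]\quad\text{in }KK(A,\bar B); \]
\item there is a unital embedding $A\to B$ which is a KK-equivalence and has Cuntz-dense image.
\end{enumerate}
Every embedding as in \emph{(iii)} is approximately unitarily equivalent to an isomorphism.
Given $\kappa$ as in \emph{(ii)}, some isomorphism has the same class as $\kappa$ in $KK(A,B_\infty)$.
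\end{thm}

\begin{remark}
Null sequences tend to zero in the $2$-norm, uniformly over all tracial states, and under strict comparison the converse holds.
In that case $\bar A$ is Ozawa's uniform tracial completion \cite{Ozawa}; for a unique trace it is the hyperfinite II$_1$ factor.
So $\bar A$ takes the place of the traces in the Elliott invariant, and the equation in (ii) takes the place of their pairing with $K_0$.
If $A$ satisfies the UCT and $K_*(A)$ is free, this equation can be checked on $K_*$.

In general $\bar A$ is a large invariant, and no list of the possible completions is claimed here.
It does not determine $A$: the proof of Theorem \ref{thm:ASH} changes $K_1$ without changing the completion.
What makes it usable is that a completion can be recognized from any Cuntz-dense subalgebra.
\end{remark}

\begin{question}
Is there a version of Theorem \ref{thm:Main} for stably finite algebras of higher stable rank?
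\end{question}

\section{Hilbert modules inside the null ideal}
\label{sec:Modules}

In this section and the next, $A,B\in\C$ and $N:=N_B$.

An element $(x_n)\in B_\infty$ lies in $N$ if and only if $\dist(x_n,\{r\mid r\precsim c_k\})\to0$ for every $k$.
These are countably many conditions, so the usual diagonal argument (Kirchberg's $\e$-test \cite[Lemma A.1]{Kirchberg}) applies to $N$.
That is, consider countably many $*$-polynomial equations with coefficients in $B_\infty$, in countably many unknowns with prescribed norm bounds.
If every finite subsystem has approximate solutions in $N$, then the system has an exact solution in $N$.
Applying this to a quasicentral approximate unit, we see that for each separable $E\subset B_\infty$ there is a positive contraction $e\in N$ that commutes with $E$ and acts as a unit on $E\cap N$.

Call a unital $*$-homomorphism $\theta:A\to B^\infty$ \textbf{large} if, for every nonzero $c\in A_+$, there is a nonzero $c'\in B_+$ with $c'\precsim\theta(c)$ in $B^\infty$.

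\begin{lemma}
\label{lem:IsoLarge}
If $\theta:\bar A\to\bar B$ is an isomorphism of completions, then $\theta|_A$ is large.
\end{lemma}

\begin{proof}
Let $c\in A_+$ have norm one, and let $(b_m)$ be a null sequence of positive elements of norm one in $B$.
Then $x_m:=\theta^{-1}(b_m)$ is null.
So, for some $m$, a positive representing sequence $(a_n)$ of $x_m$ is eventually in $V((c-\frac12)_+,\frac14)$.
By (C1) and (C2), for large $n$ there is $s_n\in\overline{(c-\frac12)_+A}$ with $s_n^*s_n=(a_n-\frac12)_+$.
The bounded sequence $s=(s_n)$ satisfies $g(c)s=s$, where $g(t):=\min(2t,1)$.
Hence $(x_m-\frac12)_+\precsim c$ in $A^\infty$.
Applying the extension of $\theta$ to $A^\infty$ gives $0\neq(b_m-\frac12)_+\precsim\theta(c)$.
\end{proof}

\begin{lemma}
\label{lem:Compare}
Let $\theta:A\to B^\infty$ be large, let $c\in A_+$ be nonzero, and let $d\in B_\infty$ be a positive lift of $\theta(c)$.
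For every $f\in N_+$, there is $s\in N\cap\overline{dB_\infty}$ with $s^*s=f$.
\end{lemma}

\begin{proof}
By largeness and (C2), there are a nonzero $c'\in B_+$, $\delta>0$, and $v\in B_\infty$ such that $c'-v^*(d-\delta)_+v\in N$.
Choose $\e>0$ and $t\in B_+$ with $\|t\|=1$ and $t\oplus t\precsim(c'-\e)_+$.
Represent $d$ and $f$ by bounded sequences of positive elements.
For large $n$, the element $c'$ is within $\e$ of $v_n^*(d_n-\delta)_+v_n+r_n$ for some $r_n\precsim(t-\frac12)_+$.
By (C1),
\[ t\oplus t\precsim(d_n-\delta)_+\oplus(t-\tfrac12)_+, \]
and (C3) gives $t\precsim(d_n-\delta)_+$.

Since $f$ is null, there are $\e_n\to0$ with $(f_n-\e_n)_+\precsim t$ for large $n$.
By (C2), there is $s_n\in\overline{(d_n-\delta)_+B}$ with $s_n^*s_n=(f_n-2\e_n)_+$.
Then $s:=(s_n)$ satisfies $s^*s=f$, so $s\in N$.
Also $g(d)s=s$, where $g(\lambda):=\min(\lambda/\delta,1)$.
\end{proof}

Fix a large map $\theta:A\to B^\infty$.
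Let $E\subset B_\infty$ be a separable unital C*-subalgebra with $\theta(A)\subset q(E)$, and put $I:=E\cap N$.
For $a\in A$, the symbol $\tilde a$ denotes a lift of $\theta(a)$ to $E$.

\begin{prop}
\label{prop:Embed}
Let $\pi$ be a unital representation of $A$ on a Hilbert $I$-module $\X$.
There is a linear map $T:\X\to N$ such that, for $x,x'\in\X$ and $a\in A$,
\[ T(x)^*T(x')=\langle x,x'\rangle,\qquad I\,T(x)=0,\qquad \tilde aT(x)=T(\pi(a)x). \]
\end{prop}

\begin{proof}
Let $\Y:=\{y\in N\mid Iy=0\}$, a Hilbert $N$-module which need not be countably generated.
The formula $a\cdot y:=\tilde ay$ does not depend on the lift, and it defines a unital representation of $A$ on $\Y$.
Let $e\in N$ be a positive contraction that commutes with $E$ and acts as a unit on $I$.
Let $\rho$ be a pure state on $A$.

We first find $s\in\Y$ such that
\begin{equation}
\label{eq:Vector}
s^*(a\cdot s)=\rho(a)e,\qquad a\in A.
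\end{equation}
Given a finite set $F\subset A$ and $\e>0$, excision \cite[Proposition 2.2]{AAP} gives $b\in A_+$ of norm one with $\|bab-\rho(a)b^2\|<\e$ for $a\in F$.
Lift $b$ to a positive contraction in $E$ and apply functional calculus.
After changing $b$ slightly, we obtain a nonzero $c\in A_+$ and positive lifts with $\tilde b\tilde c=\tilde c$.
The element $d:=(1-e)\tilde c$ is a positive lift of $\theta(c)$, with $Id=0$ and $\tilde bd=d$.
By Lemma \ref{lem:Compare}, there is $s\in\Y$ with $s^*s=e$ and $b\cdot s=s$.
For $a\in F$,
\[ \|s^*(a\cdot s)-\rho(a)e\|=\big\|s^*\big((bab-\rho(a)b^2)\cdot s\big)\big\|<\e. \]
The diagonal argument now gives \eqref{eq:Vector}.

Let $(H,\pi_0,\xi)$ be the GNS triple of $\rho$.
By \eqref{eq:Vector}, the formula
\[ T_0(\pi_0(a)\xi\otimes i):=(a\cdot s)i \]
defines a map $T_0:H\otimes I\to\Y$ that preserves inner products and intertwines the actions of $A$.
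By (K1), there are isometries $U_m:\X\to H\otimes I$ with $\|U_m\pi(a)-\pi_0(a)U_m\|\to0$.
The maps $T_0U_m$ satisfy the first two required equations exactly, and the third in the limit.

Apply the diagonal argument to the unknowns $T(x)$, with $x$ in a countable dense $\mathbb Q[i]$-linear subspace of $\X$ that is invariant under a countable dense subset of $A$.
The first equation makes the solution $\mathbb Q[i]$-linear and isometric, so it extends to $\X$.
\end{proof}

We will use $T$ in the following way.
Put $\W:=I\oplus\X$, and define $R:\W\to N$ by $R(i,x):=i+T(x)$.
Since $I$ annihilates $T(\X)$, the map $R$ preserves inner products.
So there is an injective $*$-homomorphism $\Psi:\K(\W)\to N$ that sends the rank-one operator $w\langle w',\cdot\rangle$ to $R(w)R(w')^*$.
For $k\in\K(\W)$, $w\in\W$, $a\in A$, and $i\in I$, we have
\begin{equation}
\label{eq:Transfer}
\begin{gathered}
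\Psi(k)R(w)=R(kw),\qquad \Psi(i\oplus0)=i,\\
\tilde aR(w)=R\big((\tilde a\oplus\pi(a))w\big).
\end{gathered}
\end{equation}
Thus $D:=\Psi(\K(\W))$ contains $I$ and is stable under left and right multiplication by every $\tilde a$.
By the first equation, \emph{the norm of an element of $D$ equals its norm as an operator on $R(\W)$}.

\begin{lemma}
\label{lem:Realize}
In this situation, suppose that $\pi'$ is a unital representation of $A$ on $\W$, and that $k(a):=\pi'(a)-\tilde a\oplus\pi(a)$ is compact for all $a\in A$.
Then $\psi(a):=\tilde a+\Psi(k(a))$ defines a unital $*$-homomorphism $A\to B_\infty$ with $q\circ\psi=\theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:Transfer}, $\psi(a)$ does not depend on the choice of $\tilde a$, and $\psi(a)R(w)=R(\pi'(a)w)$.
The elements
\[ \psi(ab)-\psi(a)\psi(b),\quad \psi(a^*)-\psi(a)^*,\quad \psi(a+\lambda b)-\psi(a)-\lambda\psi(b),\quad \psi(1)-1 \]
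lie in $D$, because the corresponding expressions in the lifts lie in $I$.
They annihilate $R(\W)$, so they are zero.
\end{proof}

\section{Classification of lifts}
\label{sec:Lifts}

A \textbf{lift} of $\theta:A\to B^\infty$ is a unital $*$-homomorphism $\phi:A\to B_\infty$ with $q\circ\phi=\theta$.

\begin{thm}
\label{thm:Lifts}
Let $A,B\in\C$ and let $\theta:A\to B^\infty$ be large.
\begin{enumerate}
\item If some $\kappa\in KK(A,B_\infty)$ satisfies $[q]\circ\kappa=[\theta]$ and $\kappa[1]=[1]$, then $\theta$ has a lift.
\item If $\phi$ is a lift and $x\in KK(A,N)$ satisfies $x[1]=0$, then there is a lift $\psi$ with $[\psi,\phi]=x$.
\item If $\phi,\psi$ are lifts and $[\psi,\phi]=0$ in $KK(A,N)$, then $\psi=\Ad(u)\circ\phi$ for some unitary $u\in1+N$.
\end{enumerate}
\end{thm}

We need one observation about unitaries.
By stable rank one, a unitary in $M_n(B^\infty)$ is represented by a bounded sequence of invertible elements, and their polar parts give a unitary lift in $M_n(B_\infty)$.
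Hence
\begin{equation}
\label{eq:K0inj}
K_0(N)\to K_0(B_\infty)\text{ is injective.}
\end{equation}
Adjoining unitary lifts countably many times, we can likewise enlarge any separable $E\subset B_\infty$, keeping it separable, so that $K_0(E\cap N)\to K_0(E)$ is injective.

\begin{proof}[Proof of Theorem \ref{thm:Lifts}]
In each part we choose a separable unital $E\subset B_\infty$ with $\theta(A)\subset q(E)$, so large that the given maps, classes, and equalities are already defined over $E$, $I:=E\cap N$, and $q(E)$.

(iii):
By (K2), there are a unital representation $\pi$ on some $\X$ and unitaries $w_m\in1+\K(I\oplus\X)$ with $\Ad(w_m)\circ(\phi\oplus\pi)\to\psi\oplus\pi$.
Construct $R,\Psi,D$ from $\pi$, and put $u_m:=1+\Psi(w_m-1)$, a unitary in $1+N$.
Since $\phi(a)-\psi(a)\in I$, the element $u_m\phi(a)-\psi(a)u_m$ lies in $D$.
By \eqref{eq:Transfer}, it acts on $R(\W)$ as
\[ w_m(\phi\oplus\pi)(a)-(\psi\oplus\pi)(a)w_m, \]
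so its norm tends to $0$.
The diagonal argument gives $u$.

(ii):
Represent $x$ by a Cuntz pair $(\pi_2,\pi_1)$ over $I$.
By Lemma \ref{lem:Unit}, after adding a common summand and conjugating $\pi_2$ by a unitary in $1+\K$, we may assume that $\pi_2(1)=\pi_1(1)$.
Restrict to the range $\X$ of this projection, so that both representations are unital.
Lemma \ref{lem:Realize}, with $\pi:=\pi_1$, $\pi':=\phi\oplus\pi_2$, and $\tilde a:=\phi(a)$, gives a lift $\psi$.

The differences $\psi(a)-\phi(a)$ lie in $D$.
So $[\psi,\phi]$ is the image under $\Psi$ of the class of $(\phi\oplus\pi_2,\phi\oplus\pi_1)$ in $KK(A,\K(I\oplus\X))$.
The latter class is the image of $x$ under the corner embedding $I\to\K(I\oplus\X)$.
The composition of this embedding with $\Psi$ is the inclusion $I\subset N$, so $[\psi,\phi]=x$.

(i):
Arrange also that the inclusion $j:I\to E$ is injective on $K_0$.
Since $[\theta]\in KK(A,q(E))$ lifts to $KK(A,E)$, the pullback along $\theta$ of the extension $0\to I\to E\to q(E)\to0$ has class zero in $KK^1(A,I)=\mathrm{Ext}(A,I)$.
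This means that there are representations $\pi_1$ on a Hilbert $I$-module $\X$ and $\pi_2$ on $I\oplus\X$, possibly nonunital, such that
\begin{equation}
\label{eq:Virtual}
\pi_2(a)-\tilde a\oplus\pi_1(a)\in\K(I\oplus\X),\qquad a\in A.
\end{equation}
Call $[\pi_2(1),1\oplus\pi_1(1)]\in K_0(I)$ the index of such a pair.
We will arrange for it to vanish.

Add $\pi_0\oplus0$ to both representations.
By (K1) and the stabilization theorem, we may then assume that $\pi_1=\pi_0\oplus0$ on $\X=(H\oplus H)\otimes I$.
Now $\pi_1$ also acts on $(H\oplus H)\otimes E$, and \eqref{eq:Virtual} extends $\pi_2$ to a map into the operators on $E\oplus((H\oplus H)\otimes E)$.
This extension is a $*$-homomorphism, since its defects lie in the ideal $\K(I\oplus\X)$ and vanish on $I\oplus\X$.
As $E$ is unital, $(\pi_2,0\oplus\pi_1)$ is a Cuntz pair over $E$.
Its class $s$ satisfies
\[ [q]\circ s=[\theta],\qquad s[1]=[1]+j_*(\text{index}). \]
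By exactness, $\kappa-s=[j]\circ x$ for some $x\in KK(A,I)$.
Add a Cuntz pair representing $x$ to $(\pi_2,\pi_1)$.
Then \eqref{eq:Virtual} still holds, and $j_*$ sends the new index to $\kappa[1]-[1]=0$.
So the new index is zero.

By Lemma \ref{lem:Unit}, we may now assume that $\pi_2(1)=1\oplus\pi_1(1)$.
Replacing $\X$ by $\pi_1(1)\X$ makes both representations unital, and Lemma \ref{lem:Realize} gives a lift.
\end{proof}

\section{Sufficient conditions for isomorphism}
\label{sec:Suff}

We first pass from maps into $B_\infty$ to maps into $B$.
The last part of the next proof is the intertwining through reparametrizations of \cite[Theorem 4.3]{Gabe}, with added control on the unitaries.

\begin{prop}
\label{prop:Exist}
Let $A,B\in\C$ and let $\theta:A\to\bar B\subset B^\infty$ be large.
Suppose that $\kappa\in KK(A,B)$ satisfies $[\iota_B]\circ\kappa=[\theta]$ in $KK(A,\bar B)$ and $\kappa[1]=[1]$.
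Then there is a unitary $v\in\bar B$ such that $\phi:=\Ad(v)\circ\theta$ maps $A$ into $B$, and $[\phi]=\kappa$ in $KK(A,B_\infty)$.
\end{prop}

\begin{proof}
Consider the homotopy pullbacks
\begin{align*}
P&:=\{(a,f,b)\in A\oplus C([0,1],\bar B)\oplus B\mid f(0)=\theta(a),\ f(1)=b\},\\
P'&:=\{(a,f,b)\in A\oplus C([0,1],B^\infty)\oplus B_\infty\mid f(0)=\theta(a),\ f(1)=q(b)\}.
\end{align*}
The Mayer--Vietoris sequence gives a class in $KK(A,P)$ that maps to $\id_A$ in $KK(A,A)$ and to $\kappa$ in $KK(A,B)$.
Let $s$ be its image in $KK(A,P')$.
Reparametrizations act on $P'$ and fix $P$ pointwise, so they fix $s$.

By Theorem \ref{thm:Lifts} (i), $\theta$ has a lift $\psi_0$.
Each lift $\psi$ gives a splitting $\hat\psi(a):=(a,\theta(a),\psi(a))$ of $P'\to A$.
The kernel of $P'\to A$ is the mapping cone of $q$, which contains $N_B$ as an ideal with contractible quotient.
So there is an exact sequence
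\[ 0\to KK(A,N_B)\xrightarrow{\ j\ }KK(A,P')\to KK(A,A)\to0, \]
and $j[\psi,\psi_0]=[\hat\psi]-[\hat\psi_0]$.
Write $s-[\hat\psi_0]=j(x)$.
The image of $x[1]$ in $K_0(B_\infty)$ is $\kappa[1]-[1]=0$, so $x[1]=0$ by \eqref{eq:K0inj}.
Theorem \ref{thm:Lifts} (ii) now gives a lift $\psi$ with $[\hat\psi]=s$.
In particular, $[\psi]=\kappa$ in $KK(A,B_\infty)$.

For every reparametrization $\nu^*$, the map $\nu^*\circ\psi$ is again a lift of $\theta$, and
\[ j[\nu^*\circ\psi,\psi]=\nu^*s-s=0. \]
By Theorem \ref{thm:Lifts} (iii), all reparametrizations of $\psi$ are therefore conjugate by unitaries in $1+N_B$.

Represent $\psi(a)$ by a bounded sequence $(\psi_n(a))$, and let $F_1\subset F_2\subset\cdots$ be finite sets with dense union in $A$.
For each $k$, and all sufficiently large $n,n'$, there is a unitary $z\in B$ with
\[ z-1\in V_k,\qquad \|z\psi_{n'}(a)z^*-\psi_n(a)\|<2^{-k},\quad a\in F_k. \]
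Indeed, a sequence of pairs $(n,n')$ tending to infinity for which this fails would give two reparametrizations of $\psi$ that are not conjugate by a unitary in $1+N_B$.
So we may choose $\nu(1)<\nu(2)<\cdots$ and unitaries $z_k$ as above for the pairs $(n,n')=(\nu(k),\nu(k+1))$.

Put $y_k:=z_1\cdots z_{k-1}$.
The sequence $y_k\psi_{\nu(k)}(a)y_k^*$ converges in norm for $a$ in a dense set, and hence for all $a\in A$.
The limit is a unital $*$-homomorphism $\phi:A\to B$ with $\phi=\Ad(y)\circ\nu^*\circ\psi$ in $B_\infty$, where $y:=(y_k)$.
This gives $[\phi]=\kappa$ in $KK(A,B_\infty)$.
Since $y_{k+1}-y_k\in V_k$, the sequence $(y_k)$ is Cauchy.
Thus $v:=q(y)$ lies in $\bar B$, and $\phi=\Ad(v)\circ\theta$.
\end{proof}

The class of $\phi$ in $KK(A,B)$ need not equal $\kappa$.
The next lemma, a form of the familiar fact that phantom maps compose to zero, shows that the difference does not affect invertibility.

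\begin{lemma}
\label{lem:Phantom}
Let $B$ be separable and nuclear.
If $z\in KK(B,B)$ vanishes in $KK(B,B_\infty)$, then $z\circ z=0$.
\end{lemma}

\begin{proof}
Let $\Delta:B\to\ell^\infty(B)$ be the diagonal map and let $\lambda(b)_n:=b_{n+1}$ be the shift.
By exactness, there are $y\in KK(B,c_0(B))$ and a separable $\lambda$-invariant C*-algebra $C\subset\ell^\infty(B)$, containing $c_0(B)$ and $\Delta(B)$, such that $i\circ y=\Delta\circ z$ in $KK(B,C)$.
Here $i:c_0(B)\to C$ is the inclusion.
Since $\lambda\circ\Delta=\Delta$, the class $p:=y-\lambda\circ y$ satisfies $i\circ p=0$.
Let $\Sigma\in KK(c_0(B),B)$ be the class of the diagonal embedding $c_0(B)\to B\otimes\K$.
Since $\Sigma=\mathrm{ev}_1+\Sigma\circ\lambda$, we have $\Sigma\circ p=\mathrm{ev}_1\circ y=z$.

A Cuntz pair representing $y$ is a sequence of Cuntz pairs $(\pi_n,\pi_n')$ over $B$, each of class $z$, with $\|\pi_n(b)-\pi_n'(b)\|\to0$ for $b\in B$.
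As $C$ is separable, we can pass to a subsequence so that $\|\pi_n(b_n)-\pi_n'(b_n)\|\to0$ for all $(b_n)\in C$.
This defines a class $Y\in KK(C,c_0(B))$.
The classes $\Sigma\circ Y\circ i$ and $z\circ\Sigma$ both restrict to $z$ on each summand of $c_0(B)$.
They are therefore equal, by countable additivity in the first variable \cite[Theorem 19.7.1]{Blackadar}.
Hence $z\circ z=z\circ\Sigma\circ p=\Sigma\circ Y\circ i\circ p=0$.
\end{proof}

\begin{prop}
\label{prop:Rigid}
Let $j:A\to B$ be a Cuntz-dense inclusion of algebras in $\C$.
If $j$ is a KK-equivalence, then it is approximately unitarily equivalent to an isomorphism.
\end{prop}

\begin{proof}
Write $\delta_A:A\to A_\infty$ and $\delta_B:B\to B_\infty$ for the inclusions.
By Lemmas \ref{lem:Dense} and \ref{lem:IsoLarge}, the inclusion $\theta:B\to B^\infty=A^\infty$ is large as a map into $A^\infty$.
The maps $q\circ\delta_A$ and $q\circ\delta_B$ are large as well.

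The class $\kappa:=[\delta_A]\circ[j]^{-1}\in KK(B,A_\infty)$ preserves the unit.
Also $[q]\circ\kappa=[\theta]$, since the two sides agree after composition with $[j]$.
By Theorem \ref{thm:Lifts} (i), $\theta$ has a lift $\psi_0:B\to A_\infty$.
Both $\psi_0\circ j$ and $\delta_A$ lift $q\circ\delta_A$.
Put $x:=[\psi_0\circ j,\delta_A]\in KK(A,N_A)$, and note that $x[1]=0$.
By Theorem \ref{thm:Lifts} (ii), there is a lift $\psi$ of $\theta$ with $[\psi,\psi_0]=-x\circ[j]^{-1}$.
Then $[\psi\circ j,\delta_A]=0$.
By Theorem \ref{thm:Lifts} (iii), after conjugating $\psi$ by a unitary in $1+N_A$, we have $\psi\circ j=\delta_A$.

Now regard $\psi$ as a map into $B_\infty$.
It is a lift of $q\circ\delta_B$, and it agrees with $\delta_B$ on $A$.
So $[\psi,\delta_B]\circ[j]=0$, whence $[\psi,\delta_B]=0$ in $KK(B,N_B)$.
Theorem \ref{thm:Lifts} (iii) gives a unitary $w\in B_\infty$ with $w^*bw=\psi(b)\in A_\infty$ for $b\in B$.
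Representing $w$ by unitaries $w_n\in B$, we obtain
\[ \|w_na-aw_n\|\to0,\qquad \dist(w_n^*bw_n,A)\to0,\qquad a\in A,\ b\in B. \]
These are the hypotheses of the one-sided intertwining argument \cite[Proposition 2.3.5]{Rordam}, whose conclusion is the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
(i) $\Rightarrow$ (ii) is clear, and (iii) $\Rightarrow$ (i) is Proposition \ref{prop:Rigid}.

(ii) $\Rightarrow$ (iii):
By Lemma \ref{lem:IsoLarge} and Proposition \ref{prop:Exist}, there is a unitary $v\in\bar B$ such that $\Ad(v)\circ\theta$ restricts to a map $\phi:A\to B$, with $[\phi]=\kappa$ in $KK(A,B_\infty)$.
Its image is Cuntz-dense by Lemma \ref{lem:Dense}.
The class $z:=[\phi]\circ\kappa^{-1}-1$ vanishes in $KK(B,B_\infty)$.
So $1+z$ is invertible by Lemma \ref{lem:Phantom}, and hence so is $[\phi]$.

Approximately unitarily equivalent maps have the same class in $KK(A,B_\infty)$, so the last two statements follow from Proposition \ref{prop:Rigid}.
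\end{proof}

\section{Algebras with the K-theory of \texorpdfstring{$\mathcal Z$}{Z}, and crossed products}
\label{sec:Applications}

\begin{cor}
\label{cor:Z}
Let $A,B\in\C$, and suppose that the unital maps $\mathbb C\to A$ and $\mathbb C\to B$ are KK-equivalences.
\begin{enumerate}
\item $A\cong B$ if and only if there is an isomorphism of completions $\bar A\to\bar B$.
\item An automorphism $\alpha$ of $A$ is approximately inner if and only if there are unitaries $u_n\in A$ such that $(u_nau_n^*-\alpha(a))$ is null for every $a\in A$.
\end{enumerate}
\end{cor}

\begin{proof}
For any $D$, a class in $KK(A,D)$ is determined by its value on $[1]$.
So in (i), the compatibility condition of Theorem \ref{thm:Main} (ii) is automatic.
In (ii), the maps $\Ad((u_n))|_A$ and $\alpha$ are lifts of the same large map, and their class in $KK(A,N_A)$ is zero.
Theorem \ref{thm:Lifts} (iii) applies.
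\end{proof}

By the K\"unneth formula, the hypothesis holds for every $A\in\C$ in the UCT class with $A\otimes A\cong\mathcal Z$.
Such algebras, which fall under \cite[Question 2.4 (ii)]{Tikuisis}, are thus determined by their completions.

Let us turn to dynamics.

\begin{thm}
\label{thm:ASH}
Let $\gamma$ be a minimal homeomorphism of an infinite compact metric space $X$.
Then $C(X)\rtimes_\gamma\Z$ is the closure of an increasing union of subhomogeneous C*-subalgebras.
\end{thm}

Write $A:=C(X)\rtimes_\gamma\Z$, with canonical unitary $u$ satisfying $ugu^*=g\circ\gamma^{-1}$.
For $y\in X$, let $A_y:=C^*(C(X),uC_0(X\setminus\{y\}))$ be the orbit-breaking subalgebra.
We use the following known facts.
\begin{itemize}
\item[(D1)] $A$ and $A_y$ are simple and nuclear and satisfy the UCT, and $A_y$ is the closure of an increasing union of subhomogeneous subalgebras \cite[Section 2]{LP}. Both have stable rank one \cite{AL}.
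\item[(D2)] The inclusion induces $K_0(A_y)\cong K_0(A)$ and $K_1(A_y)\oplus\Z[u]\cong K_1(A)$; see \cite[Theorem 4.1]{Phillips:RSH}.
\item[(D3)] If $D$ is $A$ or $A_y$, each nonzero $c\in D_+$ is Cuntz above a nonzero element of $C(X)_+$, in $D$.
\end{itemize}
For (D3), let $\mathbb E:A\to C(X)$ be the conditional expectation.
Freeness gives $g\in C(X)_+$ with $\|gcg-g\mathbb E(c)g\|<\|g\mathbb E(c)g\|$, and (C1) applies.

Breaking an orbit removes a copy of $\Z$ from $K_1$.
We first add such a copy, by blowing up an orbit into circles, and then break an orbit of the new system.
Extensions and orbit-breaking were combined to adjust K-theory by Deeley, Putnam, and Strung \cite{DPS}.
To compare the completions we use the next lemma, whose hypothesis is modelled on Phillips's large subalgebras \cite{Phillips:Large}.

\begin{lemma}
\label{lem:Criterion}
Let $D\subset B$ be a unital inclusion of algebras in $\C$.
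Suppose that each nonzero element of $B_+$ is Cuntz above a nonzero element of $D_+$.
Suppose also that there is a sequence of positive contractions $g_n\in D$, null in $D$, with $\dist((1-g_n)b,D)\to0$ for all $b\in B$.
Then the inclusion is Cuntz-dense.
\end{lemma}

\begin{proof}
The first hypothesis gives $N_D\subset N_B$.
Writing $b=(1-g_n)b+g_nb$ gives $B\subset D_\infty+N_B$.

Let $c_k$ and $V_k$ refer to $D$, with $k\geq3$.
Suppose that a contraction $a\in D$ is within $2^{-k}$ of an element that is Cuntz below $c_k$ in $B$.
Then $\|a-xc_kx'\|<2^{-k}$ for some $x,x'\in B$.
For large $n$, the elements $(1-g_n)x$ and $x'(1-g_n)$ are as close to $D$ as we like, so $(1-g_n)a(1-g_n)\in V_k$.
Also $g_n\in V_k$, so
\[ a=(1-g_n)a(1-g_n)+g_na+(1-g_n)ag_n\in V_k+V_k+V_k\subset V_{k-2}. \]
Hence $N_B\cap D_\infty\subset N_D$.
\end{proof}

\begin{lemma}
\label{lem:Orbit}
There are positive contractions $g_n\in C(X)$, null in $A_y$ and in $A$, with $g_n=1$ near $\gamma^l(y)$ for $|l|\leq n$.
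The inclusion $A_y\subset A$ is Cuntz-dense.
Moreover, $[u]=0$ in $K_1(\bar A)$.
\end{lemma}

\begin{proof}
For $m>0$ and $g\in C(X)$, we have $u^mg\in A_y$ if $g$ vanishes at $y,\dots,\gamma^{1-m}(y)$, and $gu^m\in A_y$ if $g$ vanishes at $\gamma(y),\dots,\gamma^m(y)$.
So, within $A_y$, a function supported close enough to $\gamma^l(y)$ can be translated forwards by any given amount if $l\geq1$, and backwards if $l\leq0$.
Both half-orbits of $y$ are dense.
Hence small enough neighbourhoods of the points $\gamma^l(y)$, $|l|\leq n$, can be translated in this way to disjoint subsets of any given nonempty open set.
With (D3), this gives $g_n$ as stated with $g_n\precsim c_n$ in $A_y$; by (D3) again, $(g_n)$ is also null in $A$.
Since $(1-g_n)gu^m\in A_y$ for $|m|\leq n$, Lemma \ref{lem:Criterion} applies.

Next let $c\in C(X)_+$ have norm one.
By minimality, there are $m\in\N$ and $\delta>0$ with $\frac1m\sum_{l<m}u^lcu^{-l}\geq\delta$.
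Let $g\in C(\T)$ be supported within distance $\delta/(4m)$ of $1$.
In a faithful representation, a unit vector $\xi$ in the range of $g(u)$ satisfies $\|u^{-l}\xi-\xi\|\leq\delta/4$ for $0\leq l<m$, and so $\langle c\xi,\xi\rangle\geq\delta/2$.
Thus $g(u)^*cg(u)\geq\frac\delta2g(u)^*g(u)$, and $g(u)\precsim c$.
By (D3), bounded sequences of functions of $u$ whose supports shrink to $1$ are therefore null.

Choose continuous $\ell_n:\T\to[0,1]$ with $\ell_n(e^{2\pi it})=t$ for $\frac1n\leq t\leq1-\frac1n$.
Then $(\ell_n(u))$ is Cauchy and defines a self-adjoint $L\in\bar A$ with $e^{2\pi iL}=u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ASH}]
There are three steps:
\begin{enumerate}
\item construct a larger crossed product $A'$, with one more generator in $K_1$;
\item show that $A$ and $A'$ have the same completion;
\item show that $A$ is isomorphic to an orbit-breaking subalgebra of $A'$.
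\end{enumerate}

(i):
Fix $y\in X$.
The space $X$ is perfect, so Tietze's theorem gives a continuous $h:X\setminus\{y\}\to[0,1]$ that has every point of $[0,1]$ as a cluster value at $y$.
Let $X_0$ be the complement of the orbit of $y$, a dense subset of $X$.
Let $X'\subset X\times\T^\Z$ be the closure of
\[ \big\{\big(x,(e^{2\pi ih(\gamma^lx)})_{l\in\Z}\big)\ \big|\ x\in X_0\big\}. \]
It is invariant under the product $\gamma'$ of $\gamma$ and the shift.
Let $p:X'\to X$ and $f_l:X'\to\T$ be the coordinate maps.
The fibres of $p$ over $X_0$ are single points, and $f_l$ maps the fibre over $\gamma^{-l}(y)$ homeomorphically onto $\T$.
A nonempty closed invariant subset of $X'$ maps onto $X$, so it contains the dense set $p^{-1}(X_0)$.
Thus $\gamma'$ is minimal.
Put $A':=C(X')\rtimes\Z$, and let $i:A\to A'$ be the inclusion.

For finite $F\subset\Z$, let $D_F:=C^*(C(X),f_l:l\in F)$.
If $l\notin F$, then $D_F$ and $D_{F\cup\{l\}}$ have the same ideal of functions vanishing on $p^{-1}(\gamma^{-l}y)$.
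The quotients are $\mathbb C$ and $C(\T)$, and $f_l$ maps to the standard generator of $C(\T)$.
By the five lemma, adjoining $f_l$ leaves $K_0$ unchanged and adds a summand $\Z[f_l]$ to $K_1$.
In the limit,
\[ K^0(X')=K^0(X),\qquad K^1(X')=K^1(X)\oplus\bigoplus_{l\in\Z}\Z[f_l], \]
and $\gamma'$ shifts the new generators.
The shift on $\bigoplus_\Z\Z$ has no invariants, and its coinvariants are $\Z$.
So the Pimsner--Voiculescu sequence and the five lemma give
\begin{equation}
\label{eq:KBlowup}
K_0(A')=K_0(A),\qquad K_1(A')=K_1(A)\oplus\Z[f_0].
\end{equation}

(ii):
Every nonempty open subset of $X'$ contains a one-point fibre of $p$, and hence contains $p^{-1}(O)$ for some nonempty open $O\subset X$.
With (D3) for $A'$, this gives the first hypothesis of Lemma \ref{lem:Criterion} for $A\subset A'$.
Take $g_n\in C(X)$ from Lemma \ref{lem:Orbit}.
If $b$ is a product of a function in $C(X)$, powers of the $f_l$, and a power of $u$, in this order, then $(1-g_n)b\in A$ for large $n$.
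Such products span a dense subspace, so $A\subset A'$ is Cuntz-dense.

Let $B:=A'_{y'}$ for some $y'\in X'$.
The inclusion $j:B\to A'$ is Cuntz-dense by Lemma \ref{lem:Orbit}.
By Lemma \ref{lem:Dense}, we can identify the completions of $A$, $A'$, and $B$ with one algebra $M$.
Let $\iota:A'\to M$ be the inclusion.

We know that $[u]=0$ in $K_1(M)$, and the same holds for $[f_0]$.
Indeed, the functions $h_n:=(1-g_n)h$ are continuous on $X$, and
\[ h_n-h_m\precsim g_n\oplus g_m,\qquad e^{2\pi ih_n}-f_0\precsim g_n. \]
So $(h_n)$ defines a self-adjoint $H\in M$ with $e^{2\pi iH}=f_0$.

(iii):
Let $S:=C_0(\mathbb R)$ and identify $K_1(\cdot)$ with $KK(S,\cdot)$.
By (D2) and the UCT, $([j],[u]):B\oplus S\to A'$ is a KK-equivalence.
Let $r\in KK(A',B)$ and $\chi\in KK(A',S)$ be the components of its inverse, so that
\[ [j]\circ r=1-[u]\circ\chi. \]
On $K_1$, the class $\chi$ induces a map $K_1(A')\to\Z$ with kernel $K_1(B)$ and $\chi[u]=1$.
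Put $w:=[f_0]-\chi[f_0]\cdot[u]$, so that $\chi(w)=0$, and define
\[ \kappa:=r\circ(1+w\circ\chi)\circ[i]\in KK(A,B). \]

Since $K_0(S)=0$, the map induced by $\kappa$ on $K_0$ is $j_*^{-1}i_*$, a unit-preserving isomorphism.
Let $G:=K_1(A)\cap\ker\chi$.
Then $K_1(A)=G\oplus\Z[u]$ and, by \eqref{eq:KBlowup}, $K_1(B)=G\oplus\Z w$.
The map induced by $\kappa$ fixes $G$ and sends $[u]$ to $w$, so it is an isomorphism too.
By the UCT, $\kappa$ is invertible.

Finally, $[\iota]\circ[u]=0$ and $[\iota]\circ w=0$ by (ii).
Therefore
\[ [\iota\circ j]\circ\kappa=[\iota]\circ(1-[u]\circ\chi)\circ(1+w\circ\chi)\circ[i]=[\iota\circ i] \]
in $KK(A,M)$.
Theorem \ref{thm:Main} gives $A\cong B$, and (D1), applied to $B$, completes the proof.
\end{proof}

\end{document}
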